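\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\vr}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}

\begin{document}

\title{Continua with prescribed homeomorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a Polish group whose identity lies on no arc in the left completion of $G$. We construct a metrizable continuum whose full group of homeomorphisms is topologically isomorphic to $G$. As an application, we show that for every $n$ there is a continuum whose homeomorphism group has dimension exactly $n$. We also determine which finite-dimensional groups with a complete left-invariant metric are homeomorphism groups of compact metrizable spaces.
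\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

The aim of this paper is to build a compact space with a given topological group as its group of homeomorphisms. Recall that a \emph{compactum} is a compact metrizable space, and a \emph{continuum} is a connected compactum. For a compactum $K$, we write $\Homeo(K)$ for the group of all homeomorphisms of $K$ onto itself. With the topology of uniform convergence, this is a Polish group.

The study of the groups arising in this way dates back to the 1950s. By \cite{dGW}, every countable group is the homeomorphism group of a continuum; abstract groups of any size are realized on non-compact spaces in \cite{dG}. Metrizable profinite groups are realized on continua, together with their topology, in \cite{GG}. There are also restrictions. Keesling proved that a locally compact homeomorphism group is zero-dimensional \cite{KeLC} (see also \cite{HM}), and that a non-trivial flow on $K$ makes $\Homeo(K)$ infinite-dimensional \cite{KeFlow}. In particular, no Lie group of positive dimension occurs.

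This leads to a problem going back to the work of Brechner \cite{Br} and Keesling: \emph{which dimensions can $\Homeo(K)$ have?} The values $0$ and $\infty$ are given by the Cantor set and the interval. Brechner showed that the homeomorphism group of the Menger curve is totally disconnected but not zero-dimensional, and Oversteegen and Tymchatyn \cite{OvT} proved that its dimension is $1$. To the best of our knowledge, it has remained open whether $1<\dim\Homeo(K)<\infty$ is possible. We solve this problem by means of a general realization theorem.

To state it, we need one more notion. A Polish group $G$ has a compatible left-invariant metric $d$. The completion $\widehat G$ of $(G,d)$ is the \emph{left completion} of $G$. As a topological space it does not depend on $d$, since any two such metrics are uniformly equivalent. We call $G$ a \emph{cli group} if $\widehat G=G$. Abelian Polish groups and locally compact Polish groups are cli. Our main result reads as follows.

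\begin{theorem}\label{t:main}
Suppose $G$ is a Polish group, and every path in $\widehat G$ starting at the identity is constant. Then there exists a continuum $K$ such that $\Homeo(K)$ is topologically isomorphic to $G$.
\end{theorem}

For a cli group, the hypothesis just says that $G$ contains no arc. For a finite-dimensional cli group, it is necessary as well as sufficient (Corollary \ref{c:finite-dim}). It does not bound the dimension, and this gives the answer to the problem above.

\begin{theorem}\label{t:dimension}
For every $n\in\{0,1,2,\ldots,\infty\}$ there exists a continuum $K$ with $\dim\Homeo(K)=n$. Moreover, $\Homeo(K)$ can be taken abelian and totally disconnected.
\end{theorem}

The proof of Theorem \ref{t:main} adapts the method of Oikhberg and Tursi \cite{OT}, who renorm $C_0(X)$ so as to prescribe its lattice isometries. They attach pairwise distinct numerical labels to a dense family of orbit closures of points and of tuples, and write the labels into the norm by smaller and smaller perturbations. An isometry must preserve each label, and this forces it into the given group. We write such labels into a topology instead. The perturbations are smaller and smaller gluings between the fibres of a product, and the label of a gluing is the number of fibres taking part in it. The new difficulty is that a homeomorphism may act differently on different fibres. We therefore repeat each piece of information at a dense set of places, which turns any such variation into a path in $\widehat G$. For pairs of points, the information we record is that of a Cayley graph, as in \cite{dG}.

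Section \ref{s:prelim} contains the facts we need about a compactification of $G$. In Section \ref{s:gluing} we construct the continuum $K$, and in Section \ref{s:homeos} we determine its homeomorphisms. Some consequences of Theorem \ref{t:main} are collected in Section \ref{s:applications}. In Section \ref{s:dimension} we construct totally disconnected abelian Polish groups of every dimension, and deduce Theorem \ref{t:dimension}. Section \ref{s:questions} lists several questions that we leave open.

Throughout, $\N=\{1,2,\ldots\}$, the identity of a group is denoted by $e$, and a \emph{path} is a continuous map defined on $[0,1]$. A map \emph{preserves} a set if it takes this set onto itself. For the dimension theory of separable metrizable spaces, we refer to \cite{En}.

\section{Topological preliminaries}\label{s:prelim}

In this section we embed $G$ in a compactum on which it acts from both sides. The space we use is a metrizable quotient of the Roelcke compactification; its description by distance functions is in the spirit of \cite{Us}. What matters for us is that countably many closed invariant sets suffice to confine a point to the left completion.

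\begin{proposition}\label{p:compactification}
Suppose $G$ satisfies the hypothesis of Theorem \ref{t:main}. There exist a compactum $\Gamma$, containing $G$ as a dense subspace, and closed sets $\Gamma_k\subset\Gamma\setminus G$ $(k\in\N)$, such that the following hold with $T=\Gamma\setminus\bigcup_k\Gamma_k$.
\begin{enumerate}
\item\label{i:actions} Left and right multiplication extend to commuting continuous actions of $G$ on $\Gamma$. Each $\Gamma_k$ is invariant under the left action.
\item\label{i:paths} Every path in $T$ starting at a point of $G$ is constant.
\item\label{i:commutant} Suppose $\phi\in\Homeo(\Gamma)$, $\phi(e)\in T$, and $\phi(pa)=\phi(p)a$ for all $p\in\Gamma$ and all $a$ in a dense subset of $G$. Then there exists $g\in G$ with $\phi(p)=gp$ for all $p\in\Gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a compatible left-invariant metric $d\leq1$ on $G$. For $g\in G$ put
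$$
p_g(x,y)=d(x,gy)\qquad(x,y\in G),
$$
and let $\Gamma$ be the closure of $\{p_g:g\in G\}$ in $[0,1]^{G\times G}$. Every $p\in\Gamma$ is $1$-Lipschitz in each variable, hence is determined by its values on a fixed countable dense subset of $G\times G$. Thus $\Gamma$ is a compactum. The map $g\mapsto p_g$ is continuous, and it is an embedding because $p_h(g,e)=d(g,h)$. We identify $g$ with $p_g$. Finally, set
$$
\Gamma_k=\{p\in\Gamma: p(x,e)\geq 1/k\text{ for all }x\in G\}.
$$
These sets are closed and disjoint from $G$, and $T=\{p:\inf_xp(x,e)=0\}$.

(\ref{i:actions}) Define $(gp)(x,y)=p(g^{-1}x,y)$ and $(pa)(x,y)=p(x,ay)$. Then $g\,p_h\,a=p_{gha}$, so we obtain commuting actions on $\Gamma$. They are jointly continuous by the Lipschitz property. The invariance of $\Gamma_k$ is clear.

(\ref{i:paths}) Suppose $p\in T$, and $(g_m)\subset G$ converges to $p$ in $\Gamma$. Given $\vr>0$, find $x\in G$ with $p(x,e)<\vr$. Then $d(x,g_m)<\vr$ for all large $m$. Hence
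\begin{equation}\label{eq:cauchy}
(g_m)\text{ is $d$-Cauchy.}
\end{equation}
Its limit $f(p)\in\widehat G$ satisfies $d(x,f(p))=p(x,e)$ for all $x\in G$, and so depends only on $p$. The map $f:T\to\widehat G$ is continuous, since
$$
d(f(p'),f(p))\leq p'(x,e)+p(x,e)\qquad(x\in G),
$$
and $p(x,e)$ can be made as small as we please. Note also that, if $f(p)=g\in G$, then $g_m\to g$ in $G$, and therefore $p=g$.

Now let $\gamma$ be a path in $T$ with $\gamma(0)=g\in G$. Left multiplication by $g^{-1}$ extends to an isometry of $\widehat G$, which takes $f\circ\gamma$ to a path starting at $e$. So $f\circ\gamma$ is constantly equal to $g$, and then so is $\gamma$.

(\ref{i:commutant}) By continuity, $\phi$ commutes with all right translations. Let $p=\phi(e)$, and find $(g_m)\subset G$ converging to $p$. By \eqref{eq:cauchy}, this sequence is $d$-Cauchy. The set $pG=\phi(G)$ is dense in $\Gamma$, and $p_e(e,e)=0$. Thus, given $\vr>0$, there exists $a\in G$ with
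$$
\vr>(pa)(e,e)=p(e,a)=\lim_md(e,g_ma)=\lim_md(g_m^{-1},a).
$$
Consequently $(g_m^{-1})$ is $d$-Cauchy too. On a Polish group, the metric $d(g,h)+d(g^{-1},h^{-1})$ is complete \cite[Section 1.2]{BK}. So $(g_m)$ converges to some $g\in G$, and $p=g$. It follows that $\phi(a)=ga$ for all $a\in G$, and we conclude by the density of $G$.
\end{proof}

We shall also use, twice, a standard fact about gluing.

\begin{lemma}\label{l:null}
Suppose $Y_1,Y_2,\ldots$ are disjoint closed subsets of a compact metric space $Y$, and $R_j$ is a closed equivalence relation on $Y_j$. Suppose the $R_j$-classes have diameter at most $\vr_j$, where $\vr_j\to0$. Then the space obtained from $Y$ by collapsing each class of each $R_j$ to a point is a compactum.
\end{lemma}

\begin{proof}
Let $R$ be the union of the diagonal of $Y$ and all the $R_j$. A convergent sequence in $R$ either has a subsequence in a single $R_j$, or converges to a point of the diagonal. So $R$ is a closed equivalence relation, and $Y/R$ is Hausdorff. A Hausdorff continuous image of a compactum is metrizable.
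\end{proof}

\section{Proof of Theorem \ref{t:main}: a gluing construction}\label{s:gluing}

In this section and the next, $G$ satisfies the hypothesis of Theorem \ref{t:main}, and $\Gamma$, $\Gamma_k$, $T$ are given by Proposition \ref{p:compactification}. The continuum $K$ will be a quotient of a product $Z\times B$. We describe in turn the fibre $Z$, the labels, the base $B$, and the gluing.

Let $Z$ be the cone over $\Gamma$, obtained from $\Gamma\times[0,1]$ by collapsing $\Gamma\times\{0\}$ to a point $o$. Denote its points by $[p,s]$. This is a path connected compactum, on which we fix a metric. The group $G$ acts on $Z$ from both sides, by $g[p,s]a=[gpa,s]$. Let $\A$ be the countable family consisting of the sets
$$
Z_q=\{[p,s]:s\leq q\}\quad(q\in\Q\cap(0,1)),\qquad
\{o\}\cup\{[p,s]:p\in\Gamma_k\}\quad(k\in\N).
$$
Each member of $\A$ is closed, invariant under the left action, contains $o$, and is different from $Z$.

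Next we make a list of the information to be recorded. Fix a dense sequence $(a_l)$ in $G$, and a countable base $\mathcal U$ of non-empty open subsets of the square $S=[0,1]^2$. For each $j\in\N$ we define a set $A_j\in\A$, a homeomorphism $\tau_j$ of $A_j$, and an open set $U_j\subset S$.
\begin{itemize}
\item As $j$ runs over the odd numbers, $(A_j,U_j)$ runs over $\A\times\mathcal U$, and each pair appears infinitely often. For odd $j$, $\tau_j$ is the identity.
\item For $j=2l$, we take $A_j=Z_{1/(l+1)}$, $\tau_j(z)=za_l$, and $U_j=S$.
\end{itemize}
Every $\tau_j$ commutes with the left action of $G$. As $\diam Z_q\to0$ when $q\to0$, we have
\begin{equation}\label{eq:small}
\lim_{j\to\infty}\ \sup_{z\in A_j}\mathrm{dist}(z,\tau_jz)=0 .
\end{equation}
Note that the graph of the right translation by $a_l$ is the closure in $\Gamma^2$ of the left orbit of $(e,a_l)$. So the odd steps record unions of orbit closures of points, and the even steps record orbit closures of pairs.

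Choose pairwise disjoint finite sets $C_j\subset U_j$ with
$$
|C_j|=j+1,\qquad\diam C_j<1/j .
$$
We call them \emph{clusters}; the cardinality of a cluster is its label. Fix a point $c_j$ in each $C_j$.

The base $B$ is obtained by inserting $\sin(1/x)$ singularities in the square. Choose a dense sequence of distinct points $x_k\in S\setminus\bigcup_jC_j$, and let $S_0=S\setminus\{x_k:k\in\N\}$. By Lemma \ref{l:null}, collapsing each cluster to a point turns $S$ into a compactum. Taking the distance to $x_k$ in that compactum, we get a continuous function $r_k:S\to[0,\infty)$ which vanishes only at $x_k$, and is constant on every cluster. Put $w_k=\sin(1/r_k)$ on $S\setminus\{x_k\}$, and define
$$
B_0=\big\{\big(x,(w_k(x))_{k}\big):x\in S_0\big\},\qquad B=\overline{B_0}\subset S\times[-1,1]^{\N}.
$$
We use the metric $|x-x'|+\sum_k2^{-k}|t_k-t'_k|$ on $S\times[-1,1]^\N$. Let $\pi:B\to S$ be the projection, and let $J_k=\pi^{-1}(x_k)$.

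Since $w_k$ is continuous away from $x_k$, the $k$-th coordinate of a point $b\in B\setminus J_k$ is $w_k(\pi(b))$. In particular, $B_0=\pi^{-1}(S_0)$, and $\pi$ maps $B_0$ homeomorphically onto $S_0$. From now on we regard the clusters as subsets of $B_0$. This does not change their diameters, because each $w_k$ is constant on each cluster.

\begin{lemma}\label{l:base}
The compactum $B$ has the following properties.
\begin{enumerate}
\item $B_0$ is dense in $B$ and path connected.
\item Each $J_k$ is an arc, and $\diam J_k\to0$.
\item\label{i:dense} Every non-empty open set $V\subset B$ contains infinitely many arcs $J_k$. For every $A\in\A$, it also contains infinitely many clusters $C_j$ with $A_j=A$.
\end{enumerate}
\end{lemma}

\begin{proof}
A convex planar set with non-empty interior stays path connected when countably many points are removed. This gives (1).

For (2), note that only the $k$-th coordinate varies on $J_k$. If $U$ is a convex neighborhood of $x_k$ in $S$, then $r_k(U\cap S_0)$ is an interval of positive numbers with infimum $0$. So $w_k(U\cap S_0)=[-1,1]$. It follows that the $k$-th coordinate maps $J_k$ homeomorphically onto $[-1,1]$, and $\diam J_k=2^{1-k}$.

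To prove (3), pick $b\in V\cap B_0$. The set $U=S\setminus\pi(B\setminus V)$ is open, contains $\pi(b)$, and satisfies $\pi^{-1}(U)\subset V$. It contains infinitely many points $x_k$, as well as a member of $\mathcal U$. Now recall how the pairs $(A_j,U_j)$ were chosen.
\end{proof}

We are ready to define $K$. For each $j\in\N$ and each $z\in A_j$, collapse to a point the subset
\begin{equation}\label{eq:glue}
\{(z,c_j)\}\cup\{(\tau_jz,c):c\in C_j\setminus\{c_j\}\}
\end{equation}
of $Z\times B$. Let $K$ be the resulting space, and let $\kappa:Z\times B\to K$ be the quotient map. For fixed $j$, the sets \eqref{eq:glue} are the classes of a closed equivalence relation on $A_j\times C_j$. By \eqref{eq:small} and Lemma \ref{l:null}, $K$ is a compactum. As $Z$ and $B$ are connected, $K$ is a continuum.

For $b\in B$, we call $K_b=\kappa(Z\times\{b\})$ the \emph{fibre} over $b$. The map $z\mapsto\kappa(z,b)$ is a homeomorphism of $Z$ onto $K_b$. For distinct $b,b'\in B$, the definition gives
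\begin{equation}\label{eq:intersection}
K_b\cap K_{b'}=
\begin{cases}
\kappa(A_j\times\{b\})&\text{if } b,b'\in C_j,\\
\emptyset&\text{if no cluster contains both } b \text{ and } b'.
\end{cases}
\end{equation}
Since $\emptyset\neq A_j\neq Z$, the intersection in the first case is a non-empty proper subset of $K_b$. In particular, different points of $B$ have different fibres.

\section{Proof of Theorem \ref{t:main}: the new space and its homeomorphisms}\label{s:homeos}

We begin with the easy half of the theorem.

\begin{lemma}\label{l:embedding}
The formula $g\,\kappa(z,b)=\kappa(gz,b)$ defines a topological isomorphism of $G$ onto a subgroup of $\Homeo(K)$.
\end{lemma}

\begin{proof}
The left action of $G$ permutes the sets \eqref{eq:glue}, so the formula defines a homomorphism $G\to\Homeo(K)$. If $g_m\to g$, then $g_mz\to gz$ uniformly on $Z$. As $\kappa$ is uniformly continuous, the homomorphism is continuous. For any fixed $b$, the orbit map $g\mapsto g\,\kappa([e,1],b)=\kappa([g,1],b)$ is a topological embedding. Hence so is the homomorphism.
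\end{proof}

It remains to show that $K$ has no other homeomorphisms. The first step is to recover the fibres from the topology of $K$.

\begin{lemma}\label{l:components}
The compact path components of $K$ are precisely the sets $L_k=\kappa(Z\times J_k)$, $k\in\N$.
\end{lemma}

\begin{proof}
Let $L_0=\kappa(Z\times B_0)$. The sets $L_0,L_1,L_2,\ldots$ are path connected by Lemma \ref{l:base}. They form a partition of $K$, since all clusters lie in $B_0$. The set $L_0$ is dense and different from $K$, hence is not compact. So it suffices to prove that a path cannot leave $L_k$ when $k\geq1$.

The function $r_k\circ\pi$ and the $k$-th coordinate are continuous on $B$, and constant on clusters. They therefore induce continuous functions $r$ and $w$ on $K$. These satisfy $L_k=\{r=0\}$, and $w=\sin(1/r)$ on $K\setminus L_k$. If some path leaves $L_k$, then a piece of it can be reparametrized as a path $\gamma$ with $r(\gamma(0))=0$, and $r(\gamma(t))>0$ for $t>0$. By the intermediate value theorem, $w\circ\gamma$ takes both values $1$ and $-1$ arbitrarily close to $0$. This contradicts its continuity.
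\end{proof}

From now on we fix $h\in\Homeo(K)$. Limits of compact sets are taken in the Hausdorff metric.

\begin{lemma}\label{l:fibres}
For every $b\in B$, we have $h(K_b)=K_b$.
\end{lemma}

\begin{proof}
First we show that $h$ permutes the fibres. Given $b\in B$, use Lemma \ref{l:base}(\ref{i:dense}) to find distinct indices $k_m$ with $J_{k_m}\to\{b\}$. Then $L_{k_m}\to K_b$. By Lemma \ref{l:components}, $h(L_{k_m})=L_{l_m}$ for some distinct $l_m\in\N$. As $\diam J_{l_m}\to0$, we can pass to a subsequence and assume that $J_{l_m}\to\{b'\}$ for some $b'\in B$. Then $h(K_b)=K_{b'}$.

The same applies to $h^{-1}$. The map $b\mapsto K_b$ is continuous and injective, so it embeds $B$ in the space of compact subsets of $K$. Consequently, there exists $\beta\in\Homeo(B)$ such that $h(K_b)=K_{\beta(b)}$ for all $b$.

Now we read off the labels. By \eqref{eq:intersection}, the number of other fibres which meet $K_b$ equals $j$ if $b\in C_j$, and equals $0$ if $b$ lies in no cluster. This number is the same for $b$ and $\beta(b)$. So $\beta(C_j)=C_j$ for every $j$. By Lemma \ref{l:base}(\ref{i:dense}), each singleton $\{b\}$ is a limit of clusters. Therefore $\beta$ is the identity.
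\end{proof}

By Lemma \ref{l:fibres}, there are unique maps $\Phi_b\in\Homeo(Z)$ with
$$
h(\kappa(z,b))=\kappa(\Phi_b(z),b)\qquad(z\in Z,\ b\in B).
$$
The graph of the map $(z,b)\mapsto\Phi_b(z)$ is the closed set
$$
\{(z,b,z'):h(\kappa(z,b))=\kappa(z',b)\}.
$$
As $Z$ is compact, this map is continuous.

\begin{lemma}\label{l:invariant}
Every $\Phi_b$ preserves every member of $\A$. Furthermore,
\begin{equation}\label{eq:commute}
\Phi_c(\tau_jz)=\tau_j\Phi_{c_j}(z)\qquad(j\in\N,\ z\in A_j,\ c\in C_j\setminus\{c_j\}).
\end{equation}
\end{lemma}

\begin{proof}
Let $c\in C_j\setminus\{c_j\}$. The map $h$ preserves $K_{c_j}\cap K_c$, so $\Phi_{c_j}(A_j)=A_j$ by \eqref{eq:intersection}. For $z\in A_j$ we then have
\begin{align*}
\kappa(\Phi_c(\tau_jz),c)&=h(\kappa(\tau_jz,c))=h(\kappa(z,c_j))\\
&=\kappa(\Phi_{c_j}(z),c_j)=\kappa(\tau_j\Phi_{c_j}(z),c),
\end{align*}
which is \eqref{eq:commute}.

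Now fix $A\in\A$. By Lemma \ref{l:base}(\ref{i:dense}), the points $c_j$ with $A_j=A$ are dense in $B$. As $A$ is closed, continuity gives $\Phi_b(A)\subset A$ for all $b$. The same argument for $h^{-1}$ gives $\Phi_b^{-1}(A)\subset A$.
\end{proof}

The next lemma is the only place where the hypothesis on paths is used.

\begin{lemma}\label{l:constant}
There exists $\phi\in\Homeo(\Gamma)$ such that $\phi(T)=T$, and
$$
\Phi_b([p,s])=[\phi(p),s]\qquad(p\in\Gamma,\ s\in[0,1],\ b\in B).
$$
\end{lemma}

\begin{proof}
Since $\Phi_b$ preserves all the sets $Z_q$, it does not change the coordinate $s$. So it fixes $o$, and for $s\in(0,1]$ we can write
$$
\Phi_b([p,s])=[\phi_{b,s}(p),s].
$$
Here $\phi_{b,s}\in\Homeo(\Gamma)$, and $\phi_{b,s}(p)$ is jointly continuous in $(b,s,p)$. Since $\Phi_b$ also preserves the other members of $\A$, the map $\phi_{b,s}$ preserves each $\Gamma_k$, hence also $T$.

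Fix $b_0\in B_0$, and let $\phi=\phi_{b_0,1}$. For $g\in G$, consider the continuous map
$$
B_0\times(0,1]\to T:\ (b,s)\mapsto\phi^{-1}(\phi_{b,s}(g)).
$$
Its domain is path connected, and its value at $(b_0,1)$ is $g$. By Proposition \ref{p:compactification}(\ref{i:paths}), it is constant. Thus $\phi_{b,s}(g)=\phi(g)$ whenever $b\in B_0$ and $g\in G$. It remains to recall that $B_0$ is dense in $B$, and $G$ is dense in $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
In view of Lemma \ref{l:embedding}, we have to show that $h$ comes from an element of $G$. Let $\phi$ be as in Lemma \ref{l:constant}. Apply \eqref{eq:commute} with $j=2l$ and $z=[p,1/(l+1)]$ to obtain
$$
\phi(pa_l)=\phi(p)a_l\qquad(p\in\Gamma,\ l\in\N).
$$
The sequence $(a_l)$ is dense in $G$, and $\phi(e)\in T$. By Proposition \ref{p:compactification}(\ref{i:commutant}), $\phi$ is the left translation by some $g\in G$. Then $h(\kappa(z,b))=\kappa(gz,b)$ for all $z$ and $b$.
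\end{proof}

\section{Applications of Theorem \ref{t:main}}\label{s:applications}

We first point out some classes of groups, not necessarily cli, to which the theorem applies.

\begin{corollary}\label{c:classes}
Each of the following groups is topologically isomorphic to the homeomorphism group of a continuum.
\begin{enumerate}
\item A closed group of surjective isometries of a complete separable metric space $Y$ without arcs, with the topology of pointwise convergence. In particular, any closed subgroup of the symmetric group $S_\infty$.
\item A closed subgroup of $\Homeo(Y)$, where $Y$ is a compactum whose one-point path components form a dense set. In particular, any closed group of homeomorphisms of the pseudo-arc.
\end{enumerate}
\end{corollary}

\begin{proof}
Denote the group by $G$, and the metric of $Y$ by $\rho$.

(1) For a dense sequence $(y_k)$ in $Y$, the formula
$$
d(g,h)=\sum_k2^{-k}\min\{1,\rho(gy_k,hy_k)\}
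$$
gives a compatible left-invariant metric on $G$. So $\widehat G$ embeds in $Y^\N$, where all paths are constant.

(2) Use the metric $d(g,h)=\sup_y\rho(g^{-1}y,h^{-1}y)$. The map $g\mapsto g^{-1}$ extends to an embedding of $\widehat G$ in the space of continuous self-maps of $Y$. Along a path of self-maps starting at the identity, every one-point path component stays fixed. By density, such a path is constant.
\end{proof}

To obtain a converse to Theorem \ref{t:main}, we quote two classical results.
\begin{itemize}
\item[(K)] (Keesling \cite{KeFlow}.) If $K$ is a compactum, and there is a non-trivial continuous homomorphism $\R\to\Homeo(K)$, then $\Homeo(K)$ is homeomorphic to $\Homeo(K)\times\ell_2$.
\item[(GP)] (Gleason and Palais \cite{GP}.) Suppose the compact metrizable subspaces of a topological group $G$ have bounded dimension. Then $G$ is a Lie group in the finer topology generated by the path components of open sets.
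\end{itemize}

\begin{corollary}\label{c:finite-dim}
For a finite-dimensional cli Polish group $G$, the following are equivalent.
\begin{enumerate}
\item $G$ is topologically isomorphic to $\Homeo(K)$ for some continuum $K$.
\item $G$ is topologically isomorphic to $\Homeo(K)$ for some compactum $K$.
\item Every continuous homomorphism $\R\to G$ is trivial.
\item $G$ contains no arc.
\end{enumerate}
\end{corollary}

\begin{proof}
The implication $(1)\Rightarrow(2)$ is trivial, $(2)\Rightarrow(3)$ follows from (K), and $(4)\Rightarrow(1)$ is Theorem \ref{t:main}. For $(3)\Rightarrow(4)$, observe that a path in $G$ remains continuous in the finer topology from (GP). If $G$ contains an arc, the Lie group in (GP) is therefore not discrete. So it has a non-trivial one-parameter subgroup, which is also continuous in the original topology.
\end{proof}

Combining Theorem \ref{t:main} with the zero-dimensionality of locally compact homeomorphism groups \cite{KeLC}, we also obtain:

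\begin{corollary}\label{c:lc}
A locally compact Polish group is topologically isomorphic to the homeomorphism group of a compactum (equivalently, of a continuum) if and only if it is totally disconnected.
\end{corollary}

\begin{remark}
By the Banach--Stone theorem, $\Homeo(K)$ is the group of lattice isometries of $C(K)$, with the strong operator topology. So the groups in Theorem \ref{t:main} are lattice isometry groups of separable spaces $C(K)$ in the $\sup$ norm. This complements \cite{OT}, where all locally compact Polish groups are obtained on spaces $C_0(X)$ after a renorming.
\end{remark}

\section{Homeomorphism groups of prescribed dimension}\label{s:dimension}

To deduce Theorem \ref{t:dimension}, we need $n$-dimensional Polish groups without arcs. Totally disconnected complete spaces of every dimension are classical (see \cite{RSW,Ku}), and totally disconnected groups of every dimension are constructed in \cite{vM}. Since we need completeness and the group structure at the same time, we give a construction in full. It iterates a variant of Erd\H{o}s' example \cite{Er}.

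We define abelian Polish groups $E_i$, and continuous homomorphisms $\sigma_i:E_i\to\R$, by recursion. Let $E_0$ be the group $\Q$ with the discrete topology, and let $\sigma_0$ be the inclusion. Given $E_i$ and $\sigma_i$, put
$$
E_{i+1}=\Big\{x=(x_k)\in E_i^\N:\sum_k|\sigma_i(x_k)|<\infty\Big\},\qquad\sigma_{i+1}(x)=\sum_k\sigma_i(x_k).
$$
The map $x\mapsto\big(x,(\sigma_i(x_k))_k\big)$ identifies $E_{i+1}$ with a closed subgroup of $E_i^\N\times\ell_1$, and we give $E_{i+1}$ the corresponding topology. By induction, each $E_i$ admits a continuous injection into the zero-dimensional space $E_0^\N$. So $E_i$ and all its countable powers are totally disconnected.

\begin{proposition}\label{p:groups}
For every $n\in\N$, the group $H_n=(E_n)^n$ has dimension $n$.
\end{proposition}

The upper bound is a consequence of the following lemma.

\begin{lemma}\label{l:upper}
For every $i\geq0$, the space $E_i^\N$ embeds topologically in $E_0^\N\times\R^i$. Consequently, $\dim E_i^\N\leq i$.
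\end{lemma}

\begin{proof}
This is trivial for $i=0$. As $(E_i^\N)^\N$ is homeomorphic to $E_i^\N$, it suffices to embed $E_{i+1}^\N$ in $(E_i^\N)^\N\times\R$. Write an element of $E_{i+1}^\N$ as $x=(x_{jk})$, where $(x_{jk})_k\in E_{i+1}$ for each $j$. Define continuous functions on $E_{i+1}^\N$ by
$$
\nu_j(x)=\sum_k|\sigma_i(x_{jk})|,\qquad\nu(x)=\sum_j2^{-j}\arctan\nu_j(x).
$$
We claim that the continuous injection $x\mapsto(x,\nu(x))$ is an embedding.

Suppose $x^{m}_{jk}\to x_{jk}$ in $E_i$ for all $j,k$, and $\nu(x^m)\to\nu(x)$. By Fatou's lemma, $\liminf_m\nu_j(x^m)\geq\nu_j(x)$ for each $j$. If we had $\limsup_m\nu_j(x^m)>\nu_j(x)$ for some $j$, then another use of Fatou's lemma, along a subsequence, would give $\limsup_m\nu(x^m)>\nu(x)$. Hence $\nu_j(x^m)\to\nu_j(x)$ for all $j$. In $\ell_1$, coordinatewise convergence together with convergence of the norms implies norm convergence. Therefore $x^m\to x$ in $E_{i+1}^\N$.
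\end{proof}

For the lower bound, we use a test space $X$ produced by the diagonal argument of \cite{RSW} (see also \cite{Ku}). Fix $n\in\N$. Let $I=[0,1]$, and let $\Delta$ be the Cantor set with its usual metric. Denote by $\F$ the family of all closed subsets of $\Delta\times I^n$ which project onto $\Delta$. It is a compactum in the Hausdorff metric, so there is a continuous surjection $\Delta\to\F:c\mapsto F(c)$. The set
$$
M=\{(c,t)\in\Delta\times I^n:(c,t)\in F(c)\}
$$
is closed, and its section over each $c\in\Delta$ is non-empty. Let $X\subset\Delta\times I^n$ consist of the points $(c,t)$ for which $t$ is the lexicographically least element of the section of $M$ over $c$. Then
\begin{equation}\label{eq:meets}
X\cap F\neq\emptyset\qquad\text{for every }F\in\F .
\end{equation}
Indeed, if $F=F(c)$, then the point of $X$ over $c$ belongs to $F$.

The lexicographic choice has the following effect. For $1\leq i\leq n$ and $y=(c,t_1,\ldots,t_{i-1})\in\Delta\times I^{i-1}$, let
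$$
\mu_i(y)=\min\big(\{1\}\cup\{t_i:(y,t_i,\ldots,t_n)\in M\text{ for some }t_{i+1},\ldots,t_n\}\big).
$$
As $M$ is compact, $\mu_i$ is lower semicontinuous. Moreover,
\begin{equation}\label{eq:lex}
t_i=\mu_i(c,t_1,\ldots,t_{i-1})\qquad\text{for all }(c,t)\in X .
\end{equation}

\begin{lemma}\label{l:lift}
Suppose $0\leq i\leq n$, $u:\Delta\times I^i\to\R$ is Lipschitz, and $\vr>0$. Then there is a continuous map $\iota:X\to E_i$ such that
$$
|\sigma_i(\iota(c,t))-u(c,t_1,\ldots,t_i)|<\vr\qquad\text{for all }(c,t)\in X.
$$
If $i\geq1$, we can make the left hand side identically zero.
\end{lemma}

\begin{proof}
For $i=0$, approximate $u$ uniformly by a locally constant function $\Delta\to\Q$. Now let $i\geq1$, and suppose the lemma holds for $i-1$. Write $y=(c,t_1,\ldots,t_{i-1})$, and let $\lambda$ be the Lipschitz constant of $u$ in its last variable. The functions
$$
s_k(y)=\inf_{y'}\big(\mu_i(y')+k\,\mathrm{dist}(y,y')\big)\qquad(k\in\N)
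$$
are Lipschitz, take values in $I$, and increase pointwise to $\mu_i$. By \eqref{eq:lex}, $s_k(y)$ increases to $t_i$ at every point of $X$.

The function $y\mapsto u(y,s_k(y))$ is Lipschitz. So there is a continuous map $\iota_k:X\to E_{i-1}$ with
$$
|\sigma_{i-1}(\iota_k(c,t))-u(y,s_k(y))|<2^{-k}\qquad\text{on }X.
$$
Put $\iota_0=0$, and $\iota=(\iota_k-\iota_{k-1})_{k\in\N}$. This is a continuous map from $X$ to $E_{i-1}^\N$. For $m\geq1$ and $(c,t)\in X$, the monotonicity of $(s_k)$ yields
$$
\sum_{k>m}\big|\sigma_{i-1}\big(\iota_k(c,t)-\iota_{k-1}(c,t)\big)\big|\leq3\cdot2^{-m}+\lambda\,(t_i-s_m(y)).
$$
In particular, $\iota$ takes values in $E_i$. The right hand side is continuous on $X$, and tends to $0$ pointwise as $m\to\infty$. Hence, given a point of $X$ and $\delta>0$, some tail of the series is below $\delta$ throughout a neighborhood of that point. This shows that $\iota$ is continuous as a map into $E_i$. Finally,
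$$
\sigma_i(\iota(c,t))=\lim_k\sigma_{i-1}(\iota_k(c,t))=\lim_ku(y,s_k(y))=u(y,t_i).\qedhere
$$
\end{proof}

Recall that a \emph{partition} between two disjoint closed sets $A$ and $A'$ is a closed set whose complement is the union of two disjoint open sets, one containing $A$ and the other containing $A'$. We need three standard facts, all concerning separable metrizable spaces.
\begin{itemize}
\item[(a)] If $\dim Y<n$, then for any $n$ pairs of disjoint closed subsets of $Y$ there are partitions between them with empty intersection \cite[Theorem 1.7.9]{En}.
\item[(b)] Suppose $X\subset Y$, and $A,A'$ are closed subsets of $Y$ with disjoint closed neighborhoods $N,N'$. For every partition $P$ in $X$ between $N\cap X$ and $N'\cap X$, there is a partition $\widetilde P$ in $Y$ between $A$ and $A'$ with $\widetilde P\cap X\subset P$ \cite[Lemma 1.2.9]{En}.
\item[(c)] Any $n$ partitions of $I^n$, one between each pair of opposite faces, have a common point \cite[Theorem 1.8.1]{En}.
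\end{itemize}

\begin{proof}[Proof of Proposition \ref{p:groups}]
By Lemma \ref{l:upper}, $\dim H_n\leq n$. Define continuous functions $\theta_1,\ldots,\theta_n$ on $H_n$ by $\theta_i(x_1,\ldots,x_n)=\sigma_n(x_i)$. Apply Lemma \ref{l:lift}, at level $n$, to each of the coordinate functions $t_1,\ldots,t_n$. We obtain a continuous map $\iota:X\to H_n$ such that
$$
\theta_i(\iota(c,t))=t_i\qquad((c,t)\in X,\ 1\leq i\leq n).
$$

Suppose that $\dim H_n<n$. By (a), there are partitions $P_i$ in $H_n$ between $\{\theta_i\leq1/3\}$ and $\{\theta_i\geq2/3\}$, with $\bigcap_iP_i=\emptyset$. Then $\iota^{-1}(P_i)$ is a partition in $X$ between $X\cap\{t_i\leq1/3\}$ and $X\cap\{t_i\geq2/3\}$. By (b), there are partitions $\widetilde P_i$ in $\Delta\times I^n$ between $\{t_i=0\}$ and $\{t_i=1\}$, with $\widetilde P_i\cap X\subset\iota^{-1}(P_i)$. So the closed set $F=\bigcap_i\widetilde P_i$ is disjoint from $X$.

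On the other hand, (c) shows that $F$ meets every cube $\{c\}\times I^n$. Thus $F\in\F$, which contradicts \eqref{eq:meets}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:dimension}]
Let $H_0=E_0$ and $H_\infty=\prod_{n\in\N}H_n$. By Proposition \ref{p:groups}, for every $n\in\{0,1,\ldots,\infty\}$, $H_n$ is a totally disconnected abelian Polish group of dimension $n$. Being abelian, it coincides with its left completion. Being totally disconnected, it has only constant paths. Now apply Theorem \ref{t:main}.
\end{proof}

\section{Questions for further study}\label{s:questions}

\begin{question}
Is every Polish group without arcs the homeomorphism group of a continuum? A positive answer would remove the cli assumption from Corollary \ref{c:finite-dim}, as that assumption is used only for $(4)\Rightarrow(1)$. We do not know whether the absence of arcs in $G$ already implies the hypothesis of Theorem \ref{t:main}.
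\end{question}

\begin{question}
Can the continuum in Theorem \ref{t:dimension} be chosen locally connected, or finite-dimensional, when $2\leq n<\infty$? Our continua have non-trivial path component structure by design, and they contain $\Gamma$, whose dimension we do not control.
\end{question}

\begin{question}
Which Polish groups containing arcs are homeomorphism groups of compacta? By (K) and (GP), such a homeomorphism group is infinite-dimensional. A natural first case is that of groups with no one-parameter subgroups, such as the measure algebra of $[0,1]$ under symmetric difference.
\end{question}

\end{document}
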